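\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\codim}{\mathop{\rm codim}\nolimits}
\newcommand{\CH}{\mathop{\rm CH}\nolimits}
\newcommand{\cor}{\mathop{\rm cor}\nolimits}
\newcommand{\Spec}{\mathop{\rm Spec}\nolimits}
\newcommand{\Qb}{\overline{\mathbb Q}}

\begin{document}

\begin{center}
\Large \bf On the locus of stably rational hypersurfaces
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{quote}\small
We prove that the stably rational hypersurfaces of degree $d$ in ${\mathbb P}^M$, with arbitrary singularities, lie in countably many subvarieties of the parameter space ${\cal F}$ of codimension at least $c\dim{\cal F}/M^5$. Here $M\geq 8$, $5\leq d\leq M$, and $c>0$ is an absolute constant. For $d=M$ the codimension is $4^M$, up to a factor polynomial in $M$.

Bibliography: 17 titles.
\end{quote}
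\vspace{0.5cm}

\noindent{\bf 1. Statement of the main result and plan of the proof.}
Fix $M\geq 8$ and let ${\cal F}$ be the projective space of complex hypersurfaces of degree $d$ in ${\mathbb P}^M$, so that $\dim{\cal F}=\binom{M+d}{M}-1$. For a subset $\Sigma\subset{\cal F}$ we write $\codim\Sigma\geq\nu$ if $\Sigma$ is contained in a countable union of closed subvarieties of codimension at least $\nu$. In that case a very general member of {\it every} irreducible family of codimension less than $\nu$ lies outside $\Sigma$.

Let ${\cal F}_{\rm srat}\subset{\cal F}$ be the set of reduced irreducible hypersurfaces that are stably rational. No condition is imposed on their singularities. Eckl and Pukhlikov \cite{EP} used birational rigidity to show that for $d=M$ rationality imposes at least $\binom{M-3}{2}+1$ conditions on a hypersurface. We show that even stable rationality imposes exponentially many conditions, and we treat all Fano hypersurfaces of degree at least five.

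{\bf Theorem 1.} {\it There is an absolute constant $c>0$ such that for $M\geq 8$ and $5\leq d\leq M$
$$
\codim{\cal F}_{\rm srat}\geq \frac{c}{M^5}\dim{\cal F},
$$
and for $d=M$
$$
\codim{\cal F}_{\rm srat}\geq \frac{c}{M^2}\dim{\cal F}.
$$
The same holds for the set of retract rational hypersurfaces.}

These estimates are optimal up to a polynomial factor, since no codimension exceeds $\dim{\cal F}$. More precisely, an irreducible hypersurface of multiplicity $d-1$ at a given point is rational, and such hypersurfaces have codimension $\binom{M+d-2}{M}$. For $d=M$ this is about $\frac14\dim{\cal F}$, and $\dim{\cal F}\sim 4^M/\sqrt{\pi M}$.

Theorem 1 comes from an explicit bound. Choose a partition
\begin{equation}\label{part}
M=e_0+e_1+\dots+e_p,\qquad p\geq 4,\quad e_0\in\{0,1\},\quad e_1,\dots,e_p\geq 2,
\end{equation}
and put $e=\max e_j$. Divide the coordinates of ${\mathbb A}^M\subset{\mathbb P}^M$ into {\it blocks} of sizes $e_j$, $j\in J$. Here $J=\{1,\dots,p\}$ if $e_0=0$, and $J=\{0,\dots,p\}$ if $e_0=1$. Call a monomial {\it reduced} if it omits at least one variable of each block. Let $\nu(l)$ be the number of reduced monomials of degree at most $l$. Thus $\nu(l)=0$ for $l<0$, and
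$$
\sum_{l\geq 0}\nu(l)T^l=\frac{\prod_{j\in J}(1-T^{e_j})}{(1-T)^{M+1}}.
$$

For $m\geq 2$ let ${\cal F}_m\subset{\cal F}$ be the set of reduced irreducible hypersurfaces $X$ that are retract rational, or admit a dominant rational map ${\mathbb P}^{M-1}\dashrightarrow X$ of degree not divisible by $m$. It contains ${\cal F}_{\rm srat}$.

{\bf Theorem 2.} {\it For every $d$, every $m\geq 2$ and every partition {\rm (\ref{part})},}
$$
\codim{\cal F}_m\geq\nu(d-me-1).
$$

For example, $m=e=2$ gives
\begin{equation}\label{del}
\codim{\cal F}_{\rm srat}\geq\sum_{i\geq 0}2^i\binom{\lfloor M/2\rfloor}{i}\binom{d-5}{i}\qquad(d\geq 5).
\end{equation}
For fixed $d$ the right hand side is asymptotic to $M^{d-5}/(d-5)!$. For $d$ close to $M$ it is better to use blocks of size about $\log_2M$. Larger values of $m$ restrict unirational parametrizations.

{\bf Corollary 1.} {\it For every $\eta\in(0,1)$ there is $\gamma>0$ such that the following holds for all large $d=M$. Outside a subset of ${\cal F}$ of codimension at least $(4-\eta)^M$, the degree of every dominant rational map from ${\mathbb P}^{M-1}$ to a reduced irreducible hypersurface is divisible by all positive integers $m\leq\gamma M/\log_2M$.}

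Theorem 1 and Corollary 1 are derived from Theorem 2 in Sec. 2.

The idea of the proof of Theorem 2 is to construct a large linear subspace of ${\cal F}$, {\it no} point of which is a specialization of a hypersurface in ${\cal F}_m$. A subvariety of small codimension cannot avoid such a subspace.

The obstruction to specialization is as follows. Let $U$ be a smooth geometrically irreducible variety, not necessarily complete, over a field $F$ of characteristic zero. Let $L$ be the function field of $U_{\overline F}$. The generic point of $U_{\overline F}$ defines an $L$-point $\delta_U$ of $U_L$. For an integer $N\geq 1$ we say that $U$ has {\it property} $(D_N)$ if
$$
N\delta_U=0\quad\mbox{in}\quad\CH_0(U_L).
$$

{\bf Proposition 1 (the test subspace).} {\it Assume that $\nu=\nu(d-me-1)>0$. There are an algebraically closed field $K\supset\Qb$ and a linear subspace $\Lambda\subset{\cal F}_K$ of dimension $\nu-1$ with the following property. For every $X_0\in\Lambda(K)$, the smooth locus of the scheme $X_0\cap{\mathbb A}^M$ contains an irreducible open subset $U_0$ which can have property $(D_N)$ only if $m$ divides $N$.}

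This is the main step, and it is proved in Sec. 3. We also need the following standard fact, whose proof is included in Sec. 4.

{\bf Proposition 2.} {\it {\rm (i)} Let $R\supset{\mathbb Q}$ be a discrete valuation ring. Let ${\cal U}$ be a smooth separated $R$-scheme of finite type, both fibres of which are non-empty and geometrically irreducible. If the generic fibre has property $(D_N)$, then so does the special fibre.

{\rm (ii)} For any field extension $F\subset F'$, a variety $U$ over $F$ has property $(D_N)$ if and only if $U_{F'}$ has it.}

{\bf Proof of Theorem 2.} Take $X\in{\cal F}_m$. Put $N=1$ if $X$ is retract rational. Otherwise let $N$ be the degree of a dominant map ${\mathbb P}^{M-1}\dashrightarrow X$, chosen so that $m\nmid N$.

Let $U$ be the smooth locus of $X\cap{\mathbb A}^M$, and let $\widetilde X\supset U$ be a smooth projective compactification. For every field $L\supset{\mathbb C}$, the zero-cycles of degree zero on $\widetilde X_L$ are annihilated by $N$ in the Chow group. In the retract rational case this is \cite[Lemme 1.5]{CTP}. In the other case it follows from the identity $f_*f^*=N$ for a morphism $f$ of degree $N$ from a smooth projective rational variety onto $\widetilde X$. Apply this to $\delta_U-o$, where $o$ is a complex point of $\widetilde X\setminus U$, and restrict to $U$. We see that $U$ has property $(D_N)$.

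Let $B\subset{\cal F}_{\Qb}$ be the smallest closed subvariety defined over $\Qb$ with $X\in B({\mathbb C})$. There are only countably many subvarieties defined over $\Qb$, so it is enough to show that $\codim B\geq\nu=\nu(d-me-1)$.

Assume that $\codim B\leq\nu-1$. Then $\dim B>0$, and $B_K$ meets the subspace $\Lambda$ of Proposition 1 in some $K$-point $X_0$. The hypersurface $X$ is obtained from the generic member of $B$ by an embedding $\Qb(B)\subset{\mathbb C}$. By Proposition 2(ii), the smooth affine part of the generic member of $B_K$ has property $(D_N)$.

Choose a discrete valuation ring $R$ of $K(B)$ dominating the local ring of $B_K$ at $X_0$. For instance, take the local ring of an exceptional divisor on the normalized blow up of that point. Let $\kappa\supset K$ be the residue field of $R$. The universal hypersurface pulls back to a flat family ${\cal X}\subset{\mathbb P}^M_R$ with special fibre $(X_0)_\kappa$.

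From the locus where ${\cal X}\cap{\mathbb A}^M_R$ is smooth over $R$, remove the closed subset $(X_0\setminus U_0)_\kappa$ of the special fibre. Proposition 2(i) applies to what remains and shows that $(U_0)_\kappa$ has property $(D_N)$. Hence so does $U_0$. This contradicts Proposition 1, since $m\nmid N$. Q.E.D.

{\bf Remark 1.} (i) The earlier estimates for the codimension of the set of rational Fano hypersurfaces come from birational rigidity and are quadratic in $M$. For $d=M$ the bound of \cite{EP} was raised to $\binom{M-1}{2}+1$ in \cite{P24}. For $d=M-1$ see \cite{P17}. For $d=M=10$ and $d=M=20$ the bound of \cite{P24} is $37$ and $172$, whereas (\ref{del}) gives $1683$ and $298\,199\,265$. On the other hand, those papers control the Zariski closure of the exceptional set and describe the Mori fibre structures. Our theorems do neither.

(ii) Stable irrationality of a very general hypersurface is the statement $\codim{\cal F}_{\rm srat}\geq 1$. It was proved for quartic threefolds by Colliot-Th\'el\`ene and Pirutka \cite{CTP}. Totaro \cite{T}, building on Koll\'ar \cite{K}, proved it for $d$ larger than about $2M/3$, and Schreieder \cite{S19} for $d$ larger than about $\log_2M$; see also \cite{LS}. Recently Hotchkiss \cite{H} settled all $d\geq 5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} settled $d=4$. The case $d=5$ of (\ref{del}) is therefore not new. We do not use these results, and we know of no earlier bound for $\codim{\cal F}_{\rm srat}$ that grows with $M$. For very general hypersurfaces, divisibility of the degrees of unirational parametrizations was studied in \cite{S21}.

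(iii) Specialization of the diagonal is due to Voisin \cite{V} and was developed in \cite{CTP}. Its use on open varieties follows Lange and Schreieder \cite{LS}. The pairing of zero-cycles with Galois cohomology is Merkurjev's \cite{M}. The use of symbols on quadric bundles goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The requirement that the symbol vanish along the boundary is Schreieder's idea \cite{S19}, on which \cite{H} also builds, and Lemma 2 below is taken from \cite{S21}. The new ingredients here are the subspace $\Lambda$ and the degeneration along a subtorus which obstructs all its members at once.

(iv) We do not determine the exact codimension, and the case $d=4$ is not covered. It is natural to ask whether the hypersurfaces with a point of multiplicity $d-1$ form the largest stably rational family.
\vspace{0.3cm}

\noindent{\bf 2. Counting reduced monomials.}
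In this section we deduce Theorem 1 and Corollary 1 from Theorem 2. Let $5\leq d\leq M$ and put
$$
\rho=\frac{d}{M+d}\leq\frac12.
$$
Let $s(l)$ be the number of all monomials of degree at most $l$ in $M$ variables. For $0\leq l\leq d$ we have $s(l-1)/s(l)=l/(M+l)\leq\rho$. A monomial which is not reduced is divisible by the product of the variables of some block. Therefore
\begin{equation}\label{union}
\nu(l)\geq s(l)-\sum_{j\in J}s(l-e_j)\geq s(l)\Bigl(1-\sum_{j\in J}\rho^{e_j}\Bigr),\qquad 0\leq l\leq d.
\end{equation}

{\bf Proposition 3.} {\it For all sufficiently large $M$ and all $5\leq d\leq M$ there is a partition {\rm (\ref{part})} with $\nu(d-2e-1)\geq s(d)/(2M^5)$. For $d=M$ there is one with $\nu(d-2e-1)\geq s(d)/(96M^2)$.}

{\bf Proof.} {\it Case 1:} $M\rho^2\leq 1$. Take $e_1=\dots=e_p=2$. Then
$$
\sum_{j\in J}\rho^{e_j}\leq\frac{M\rho^2}{2}+\rho\leq\frac12+\frac{1}{\sqrt8}<\frac67,
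$$
and (\ref{union}) gives
$$
\nu(d-5)\geq\frac{s(d-5)}{7}\geq\frac{5!}{7(2M)^5}\,s(d)\geq\frac{s(d)}{2M^5}.
$$

{\it Case 2:} $M\rho^2>1$. This includes $d=M$. Here $d>M\rho>\sqrt M$. Let $a$ be the least integer with $M\rho^a\leq 1$, so that $3\leq a\leq\log_2M+1$. For large $M$ the number $p=\lfloor M/a\rfloor$ is at least $\max(a,4)$. Hence $M$ is a sum of $p$ integers, each equal to $a$ or $a+1$. For this partition $\sum\rho^{e_j}\leq M\rho^a/a\leq 1/3$, so
\begin{equation}\label{twothirds}
\nu(l)\geq\tfrac23\,s(l),\qquad 0\leq l\leq d.
\end{equation}

Put $q=2a+3\geq 2e+1$. Since $q=O(\log M)$ and $d>\sqrt M$, we have $q^2\leq d/2$ for large $M$. Then
$$
\frac{s(d-q)}{s(d)}\geq\Bigl(\frac{d-q}{M+d}\Bigr)^q=\rho^q\Bigl(1-\frac qd\Bigr)^q\geq\frac{\rho^q}{2}.
$$
By the minimality of $a$ we have $\rho^q=\rho^{2(a-1)}\rho^5>\rho^5/M^2$. It follows that
$$
\nu(d-2e-1)\geq\nu(d-q)\geq\frac{\rho^5}{3M^2}\,s(d).
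$$
Both claims follow, because $\rho>M^{-1/2}$, and $\rho=1/2$ when $d=M$. Q.E.D.

For large $M$, Theorem 1 follows from Proposition 3 and Theorem 2 with $m=2$. For the finitely many remaining pairs $(M,d)$ the bound (\ref{del}) is at least $1$, and we decrease $c$ accordingly.

For Corollary 1, use the partition of Case 2 with $d=M$. If $m\leq\gamma M/\log_2M$ and $M$ is large, then $M-me-1\geq(1-2\gamma)M$. By Theorem 2 and (\ref{twothirds}),
$$
\codim{\cal F}_m\geq\tfrac23\,s(\lceil(1-2\gamma)M\rceil).
$$
By Stirling's formula this exceeds $(4-\eta)^M$ when $\gamma$ is small and $M$ is large. It remains to take the union of the sets ${\cal F}_m$ over these $m\geq 2$.
\vspace{0.3cm}

\noindent{\bf 3. The test subspace.}
We now prove Proposition 1. Denote the variables of the $j$-th block by $y_j$ and $x_i$, $i\in I_j$. The sets $I_1,\dots,I_p$ are non-empty and form a partition of $\{1,\dots,r\}$, where $r=M-|J|$. If $0\in J$, then $I_0=\emptyset$. We number the variables so that $j\in I_j$ for $1\leq j\leq p$. Write $x^I=\prod_{i\in I}x_i$ and set
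$$
P_j=x^{I_j}y_j-1,\qquad Z=\{P_j=0,\ j\in J\}\subset{\mathbb A}^M.
$$
Then $Z$ is a torus with coordinates $x_1,\dots,x_r$.

Two monomials restrict to the same character of $Z$ only if, in each block, their exponents differ by a constant. So distinct reduced monomials give distinct characters. In particular,
\begin{equation}\label{indep}
\mbox{\it reduced monomials are linearly independent on }Z.
\end{equation}

Put $b_1=1$ and $b_j=x_j$ for $2\leq j\leq p$. If $0\in J$, put $b_0=x_2x_4$. Let ${\cal M}$ be the set of the following monomials, and let $\Phi$ be their sum:
\begin{itemize}
\item[(a)] $x_i$, where $i=1$ or $p<i\leq r$;
\item[(b)] $x_1x_jy_1^m$, where $2\leq j\leq p$;
\item[(c)] $(y_jy_{j+1})^{m-1}$, where $2\leq j\leq p-1$;
\item[(d)] $x_2x_3y_1^{m-1}$.
\end{itemize}
The polynomials $\Phi$ and $b_jP_j^m$ have degree at most $me+1$. Apart from that, we need only two properties of this list.

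{\bf Lemma 1.} {\it {\rm (i)} On $Z$, each of the monomials $b_j$, $j\in J$, and $\mu\in{\cal M}$ equals $x^I$ times the $m$-th power of a character, for some $I\subset\{1,\dots,r\}$. These sets $I$ are pairwise distinct.

{\rm (ii)} Consider a point of $Z$ over a field with a discrete valuation $v$. If $v(\mu)\geq 0$ for all $\mu\in{\cal M}$, then $v(x_1)=\dots=v(x_r)=0$.}

{\bf Proof.} (i) On $Z$ we have $y_j^{m-1}=x^{I_j}y_j^m$. The monomials $b_1,\dots,b_p$ and those of type (a) give the empty set and each one-element set exactly once. The monomial $b_0$ and those of types (b), (c), (d) give, respectively,
$$
\{2,4\},\qquad\{1,j\},\qquad I_j\cup I_{j+1},\qquad I_1\cup\{2,3\}.
$$
The blocks met by these sets have the indices $\{2,4\}$, $\{1,j\}$, $\{j,j+1\}$ and $\{1,2,3\}$, where $j\geq 2$. So all the sets are distinct.

(ii) By (a), $v(x_i)\geq 0$ for $i\notin\{2,\dots,p\}$, and in particular for $i\in I_1$. Hence $v(y_1)\leq-v(x_1)\leq 0$, so $v(x_1y_1^m)\leq 0$. Now (b) gives $v(x_j)\geq 0$ for $2\leq j\leq p$.

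Thus $v(x_i)\geq 0$ for all $i$. It follows that $v(y_j)\leq 0$, with equality only if $v(x_i)=0$ for all $i\in I_j$. By (c), equality holds for $2\leq j\leq p$. By (d), it then holds for $j=1$ as well. Q.E.D.

For a field $E\supset\Qb$ write $H^i(E)$ for Galois cohomology with coefficients in ${\mathbb Z}/m$, identified with the group of $m$-th roots of unity. An element $u\in E^*$ has a class $(u)\in H^1(E)$, and $(u_1,\dots,u_r)$ is the cup product of such classes. We have $(-1)=0$, $(u,u)=0$, and $(u,1-u)=0$ for $u\neq 1$. We also use the following well known facts \cite{R,Se}.
\begin{itemize}
\item[(H1)] If $E$ has transcendence degree less than $r$ over an algebraically closed field, then $H^r(E)=0$.
\item[(H2)] The map $H^r(E)\to H^r(E((z)))$ is injective.
\item[(H3)] A discrete valuation $v$ on $E$, trivial on $\Qb$, with residue field $\kappa$ has a residue map $\partial_v\colon H^{r+1}(E)\to H^r(\kappa)$. It factors through the completion of $E$, and for units $u_i$ it sends $(\varphi,u_1,\dots,u_r)$ to $v(\varphi)(\bar u_1,\dots,\bar u_r)$.
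\item[(H4)] (Reciprocity.) If $C$ is a smooth projective connected curve over $L$ and $\beta\in H^{r+1}(L(C))$, then $\sum_{Q\in C}\cor_{L(Q)/L}\partial_Q\beta=0$.
\end{itemize}

{\bf Lemma 2} (Schreieder \cite{S21}){\bf .} {\it Let $u_1,\dots,u_r\in E^*$ and $\alpha=(u_1,\dots,u_r)$. Let $z_I\in E$, $I\subset\{1,\dots,r\}$, be not all zero, and put $\sigma=\sum_Iu^Iz_I^m$. If $\sigma\neq 0$, then $\alpha\cup(\sigma)=0$. If $\sigma=0$, then $\alpha=0$.}

{\bf Proof.} We use induction on $r$; the case $r=0$ is clear. Put $\beta=(u_1,\dots,u_{r-1})$ and write $\sigma=\sigma'+u_r\sigma''$, where $\sigma'$ and $\sigma''$ are sums of the same kind for $u_1,\dots,u_{r-1}$.

If $\sigma'=\sigma''=0$, then $\beta=0$ by induction. If exactly one of them vanishes, then $\sigma$ equals $\sigma'$ or $u_r\sigma''$, and the claim follows by induction from $(u_r,u_r)=0$.

Otherwise $\beta\cup(\sigma')=\beta\cup(\sigma'')=0$. For $u=-u_r\sigma''/\sigma'$ we then have $\alpha=\beta\cup(u)$ and $\sigma=\sigma'(1-u)$. If $\sigma=0$, then $u=1$ and $\alpha=0$. If $\sigma\neq 0$, then $\alpha\cup(\sigma)=\beta\cup(u,1-u)=0$. Q.E.D.

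Let $t$ be an indeterminate and $k=\overline{{\mathbb Q}(t)}$. Introduce new variables $w_j$, $j\in J$, and define $W\subset(Z\times{\mathbb A}^J)_k$ by the equation
\begin{equation}\label{W}
\sum_{j\in J}b_jw_j^m+t\,\Phi=1.
\end{equation}

{\bf Proposition 4.} {\it The scheme $W$ is smooth and irreducible of dimension $M-1$. Let $h$ be any non-zero regular function on $Z_k$, and let $U=W\setminus\{h=0\}$. If $U$ has property $(D_N)$, then $m$ divides $N$.}

{\bf Proof.} At a singular point of $W$ all the $w_j$ vanish, so $1/t$ would be a critical value of $\Phi\colon Z\to{\mathbb A}^1$. But the critical values are algebraic numbers. Hence $W$ is smooth. Equation (\ref{W}) is monic in $w_1$, and over the algebraic closure of $k(Z)$ it defines an affine part of a Fermat hypersurface of positive dimension. Hence $W$ is irreducible. Its dimension is $r+|J|-1=M-1$.

Put $L=k(W)$ and $\alpha=(x_1,\dots,x_r)\in H^r(L)$. For a point $Q$ of $U$ over any field containing $k$, we write $\alpha(Q)=(x_1(Q),\dots,x_r(Q))$.

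{\it Step 1. The class $\alpha$ has order $m$.}
Let $K_0=\Qb(x_1,\dots,x_r)$. The symbol $(x_1,\dots,x_r)$ has order $m$ in $H^r(K_0)$, since $r$ successive residues take it to $1\in{\mathbb Z}/m$. Let $K_1$ be the field of iterated Laurent series over $K_0$ in the variables $w_j$, $j\neq 1$, and let
$$
\Omega=\bigcup_{q\geq 1}K_1((t^{1/q})).
$$
By (H2) and passage to the direct limit, the symbol has order $m$ in $H^r(\Omega)$.

Embed $k$ into the field of Puiseux series in $t$ over $\Qb$, and so into $\Omega$. Comparing coefficients of powers of $t$, we see that the $x_i$ and the $w_j$, $j\neq 1$, are algebraically independent over $k$. By Hensel's lemma, $1-t\Phi-\sum_{j\neq 1}b_jw_j^m$ is an $m$-th power in $\Omega$. Sending $w_1$ to one of its $m$-th roots gives an embedding $L\subset\Omega$ which fixes the $x_i$. So $\alpha$ has order $m$.

{\it Step 2. Vanishing at the boundary.}
Let $E\supset k$ be a complete discretely valued field, with valuation $v$ trivial on $k$ and valuation ring ${\cal O}$. We claim that
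$$
\alpha(Q)=0\quad\mbox{for every}\quad Q\in U(E)\setminus U({\cal O}).
$$

Consider the values at $Q$ of the terms $b_jw_j^m$, $j\in J$, and $t\mu$, $\mu\in{\cal M}$. By (\ref{W}) their sum is $1$. Since $t$ is an $m$-th power in $k$, Lemma 1(i) shows that these terms have the form $x^Iz_I^m$, with $z_I\in E$ and pairwise distinct sets $I$.

Suppose that one of the terms, say $\tau$, has $v(\tau)<0$. Then $\tau-1=\tau u^m$ for a unit $u$, by Hensel's lemma. Moving the right hand side of (\ref{W}) into this term, we obtain a relation $\sum_Ix^Iz_I^m=0$ in which not all the $z_I$ vanish. By Lemma 2, $\alpha(Q)=0$.

Suppose now that all the terms lie in ${\cal O}$. By Lemma 1(ii) the $x_i$ are units. Then the $b_j$ are units and the $w_j$ lie in ${\cal O}$, so $Q\in W({\cal O})$. As $Q\notin U({\cal O})$, the residues $\bar x_1,\dots,\bar x_r$ satisfy the non-trivial equation $h=0$. They therefore generate a field of transcendence degree less than $r$ over $k$, and $(\bar x_1,\dots,\bar x_r)=0$ by (H1). Identify $E$ with a field of Laurent series over its residue field. Each $x_i/\bar x_i$ is then an $m$-th power, so again $\alpha(Q)=0$.

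{\it Step 3. Pairing with zero-cycles.}
For a closed point $Q\in U_L$ set
$$
\langle Q\rangle=\cor_{L(Q)/L}\alpha(Q)\in H^r(L),
$$
and extend this by linearity. We show that the resulting map vanishes on cycles rationally equivalent to zero.

Let $\Gamma\subset U_L$ be a closed integral curve and $\varphi\in L(\Gamma)^*$. Let $C^\circ$ be the normalization of $\Gamma$, and $C\supset C^\circ$ its smooth projective model. Apply (H4) to $\beta=(\varphi,x_1,\dots,x_r)$.

At a point $Q\in C^\circ$ the residue of $\beta$ is $v_Q(\varphi)\alpha(Q)$. Let $Q\in C\setminus C^\circ$. Since $C^\circ\to U_L$ is finite, the map to the affine variety $U$ does not extend to $Q$, so some regular function on $U$ has a pole there. By Step 2, $\beta$ vanishes over the completion of $L(C)$ at $Q$, and its residue is zero. Thus
$$
\sum_{Q\in C^\circ}v_Q(\varphi)\cor_{L(Q)/L}\alpha(Q)=0.
$$
Restriction followed by corestriction is multiplication by the degree, so the left hand side is $\langle\mathop{\rm div}\varphi\rangle$.

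We obtain a homomorphism $\CH_0(U_L)\to H^r(L)$ which sends $\delta_U$ to $\alpha$. If $N\delta_U=0$, then $N\alpha=0$, and $m$ divides $N$ by Step 1. Q.E.D.

The point of Proposition 4 is that $h$ is arbitrary. This is what allows us to obstruct a whole linear system.

{\bf Proof of Proposition 1.} Let $\varepsilon$ be another indeterminate and $K=\overline{k(\varepsilon)}$. Consider the non-zero polynomial
$$
g=\sum_{j\in J}b_jP_j^m+\varepsilon^m(t\,\Phi-1),\qquad\deg g\leq me+1.
$$
Let ${\cal H}$ be the $K$-span of the reduced monomials of degree at most $d-me-1$. Identifying polynomials of degree at most $d$ with forms of degree $d$, put
$$
\Lambda={\mathbb P}(g\cdot{\cal H})\subset{\cal F}_K.
$$
This is a linear subspace of dimension $\nu-1$.

Take $X_0=\{gh=0\}$, where $0\neq h\in{\cal H}$. Choose a finite extension $F$ of $k(\varepsilon)$ over which $h$ and all the $K$-irreducible factors of $g$ are defined. Let $R\subset F$ be the local ring of a place over $\varepsilon=0$. Its residue field is $k$. Multiplying $h$ by an element of $F^*$, we may assume that its coefficients lie in $R$ and that one of them is a unit. The reduction $\bar h$ is a non-zero combination of reduced monomials. By (\ref{indep}) it is a non-zero function on $Z_k$.

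Define ${\cal W}\subset({\mathbb G}_{\rm m}^M\times{\mathbb A}^J)_R$ by the equations
$$
P_j=\varepsilon w_j\quad(j\in J),\qquad\sum_{j\in J}b_jw_j^m+t\,\Phi=1.
$$
On the generic fibre the $w_j$ can be eliminated, which identifies that fibre with $\{g=0\}\subset({\mathbb G}_{\rm m}^M)_F$. The special fibre is $W$. It is smooth, and its codimension equals the number of equations. By the Jacobian criterion, ${\cal W}$ is smooth over $R$ along $W$.

Consider the open subset of ${\cal W}$ on which ${\cal W}$ is smooth over $R$ and $h$ is invertible. Its special fibre is the irreducible variety $U=W\setminus\{\bar h=0\}$. Let ${\cal U}$ be its connected component containing $U$. This scheme is regular and connected, hence irreducible, and its generic fibre ${\cal U}_F$ is non-empty by flatness.

By the choice of $F$, the irreducible open subset ${\cal U}_F$ of $\{g=0\}$ is geometrically irreducible. As $h$ is invertible on it, $U_0={\cal U}_K$ is an open subset of the smooth locus of $X_0\cap{\mathbb A}^M$. If $U_0$ has property $(D_N)$, then $U$ has it by Proposition 2, and $m$ divides $N$ by Proposition 4. Q.E.D.
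\vspace{0.3cm}

\noindent{\bf 4. Stability of property $(D_N)$ under specialization.}
It remains to prove Proposition 2. The argument is the usual one \cite{CTP,LS}.

(i) Let $F$ be the fraction field of $R$ and $\kappa$ its residue field. A rational equivalence involves finitely many curves and functions. So the relation $N\delta=0$ already holds over the function field of ${\cal U}_{F'}$, for some finite extension $F'$ of $F$. Replace $R$ by the localization of its integral closure in $F'$ at a maximal ideal. This changes $\kappa$ by a finite extension, which does not affect $(D_N)$. We may thus assume that $F'=F$.

Let $A$ be the local ring of ${\cal U}$ at the generic point of the special fibre. It is a discrete valuation ring with fraction field $L=F({\cal U}_F)$ and residue field $L_0=\kappa({\cal U}_\kappa)$. For the $A$-scheme ${\cal U}_A={\cal U}\times_R\Spec A$ there is a specialization homomorphism
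$$
\CH_0({\cal U}_L)\to\CH_0({\cal U}_{L_0}),
$$
see \cite[Sec. 20.3]{F}. It takes a closed point to the special fibre of its closure, and does not require ${\cal U}$ to be proper.

The natural map $\Spec A\to{\cal U}$ defines a section of ${\cal U}_A$, which is closed because ${\cal U}$ is separated. The generic and special points of this section are the points $\delta$ of the two fibres. Hence the relation $N\delta=0$ passes to the special fibre.

(ii) Property $(D_N)$ passes from $F$ to $F'$ by flat pull back. For the converse we may assume that $F$ is algebraically closed. By the same finiteness remark as above, $U_{F''}$ has property $(D_N)$ for some finitely generated extension $F''$ of $F$.

If $F''\neq F$, let $R$ be the local ring of a prime divisor on a normal variety over $F$ with function field $F''$. Applying (i) to $U\times_F\Spec R$, we replace $F''$ by a finitely generated extension of smaller transcendence degree. After finitely many steps we reach $F$. Q.E.D.

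This completes the proofs of Theorems 1 and 2.

\end{document}
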